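\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Aff}{{\mathbb A}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\UU}{{\mathcal U}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\we}{\wedge}
\newcommand{\ot}{\otimes}
\newcommand{\om}{\omega}
\newcommand{\bw}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Pois}{Pois}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\sgn}{sgn}

\title{Poisson structures on configuration spaces of flags and curves of genus one}
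\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the Poisson structures on the quotient of a product of $N$ flag varieties by their common simple
group of automorphisms, assuming that the locus removed in forming the quotient has codimension at least $4$.
For configurations of points in a projective space, and more generally for cominuscule factors, the scheme of Poisson
structures is the fine moduli space of $N$-pointed Gorenstein curves of genus one with a trivialized dualizing sheaf.
For complete flags in rank at least $2$ there are exactly $(N-1)!/2$ nonzero Poisson structures up to rescaling.
\end{abstract}

\section{Introduction}

Recall that a {\it Poisson structure} on a smooth complex variety $M$ is a bivector field $\Pi$ whose Schouten bracket $[\Pi,\Pi]$
vanishes. When $H^0(M,\bw^2T_M)$ is finite-dimensional, this condition cuts out a cone $\Pois(M)$ in it, defined by
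quadratic equations. A basic problem of holomorphic Poisson geometry is to describe this cone, in particular
for Fano varieties (see the surveys \cite{Beauville}, \cite{Pym}).

The answer is known for surfaces \cite{BM}, for $\PP^3$ by the work of Cerveau--Lins Neto \cite{CL}, and for Fano threefolds of Picard number one
by the work of Loray--Pereira--Touzet \cite{LPT}. In higher dimensions the equations are heavily overdetermined, and
most results concern individual components of $\Pois(M)$ or brackets with prescribed singularities
(see e.g.\ \cite{LimaP}, \cite{PS}).
In this paper we solve the problem for a classical series of varieties of unbounded dimension, the configuration spaces
$$M=(X_1\times\ldots\times X_N)/\!/G,$$
where $G$ is a simple group and the $X_i$ are flag varieties of $G$. These include the Fano varieties parametrizing $N$ points in
$\PP^{r-1}$, with $N$ prime to $r$, and in type $A$ they are moduli spaces of representations of star-shaped quivers.

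Although no curve enters the definition of $M$, the answer is given by curves of genus one. We prove that if all the $X_i$ are cominuscule
(for example, Grassmannians), then $\Pois(M)$ is isomorphic, as a scheme, to the moduli space of collections $(C,p_1,\ldots,p_N,\eta)$.
Here $C$ is a reduced connected projective Gorenstein curve, $\eta$ is a trivialization of $\om_C$, and the $p_i$ are distinct smooth points,
at least one on each component (see Theorem \ref{main-thm}). Thus $\Pois(M)$ does not depend on $G$ or on the $X_i$. It is irreducible of dimension $N+1$,
and by \cite{LP} its projectivization is Smyth's compactification $\overline{\mathcal M}_{1,N}(N-1)$ from \cite{Smyth}.
Each factor $X_i$ that is not cominuscule imposes the condition that $p_i$ is the only marked point on its component. In particular,
for complete flags in rank at least $2$ the nonzero Poisson structures correspond, up to rescaling, to cyclic orders of the factors taken up to reversal
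(see Corollary \ref{components-cor}). We also write down all the brackets explicitly. They are elliptic, trigonometric or rational,
as in the Belavin--Drinfeld classification of $r$-matrices \cite{BD}.

The proof has two steps. First, we show that every bivector field on $M$ comes from a combination $\sum a_{ij}\Omega_{ij}$ of Casimir tensors, and that
the Jacobi identity on $M$ takes the form
\begin{equation}\label{intro-eq}
(a_{ij}+a_{jk}+a_{ki})^2=b_{ij}+b_{jk}+b_{ki}
\end{equation}
for a symmetric array $(b_{ij})$. For $a_{ij}=\zeta(z_i-z_j)$ and $b_{ij}=\wp(z_i-z_j)$ this is the Frobenius--Stickelberger identity.
Second, we construct a curve from an arbitrary solution of \eqref{intro-eq}.

As an application, we show that an elliptic bracket on $M$ belongs to a pencil of Poisson brackets if and only if $N\le 9$ (see Theorem \ref{pencil-thm}).

Several ingredients are known. The use of an elliptic curve to produce Poisson brackets on moduli spaces goes back to Feigin--Odesskii \cite{FO}.
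Hua--Polishchuk extended it to moduli of complexes in \cite{HP1} and to Gorenstein curves in \cite{HP2}.
The brackets attached to cyclic orders are of the kind constructed by Fock--Rosly \cite{FR} and Lu--Mouquin \cite{LM}.
Lekili--Polishchuk \cite{LP} proved that the above moduli space of curves is an affine scheme and found equations for it.
Section \ref{curves-sec} is a variant of their construction, included because we need the equations in the form \eqref{intro-eq}.
The new point is that $M$ has no other Poisson structures, and that the Jacobi identity defines exactly this moduli scheme.

Our results require the locus removed in forming the quotient to have codimension at least $4$. For the anticanonical linearization this holds
for all large $N$, and for points in $\PP^{r-1}$ it holds when $N\ge r+6$ is prime to $r$. We do not treat the quotients that violate this condition,
nor the exceptional flag varieties whose connected automorphism group is larger than $G$.

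Here is the plan of the paper. In Section \ref{polyvector-sec} we compute the bivector fields on $M$ and derive the equations \eqref{intro-eq}.
In Section \ref{curves-sec} we identify their solutions with pointed curves. In Section \ref{classification-sec} we deduce the classification
and study pencils. We work over $\CC$.

\section{Polyvector fields on configuration spaces}\label{polyvector-sec}

\subsection{Configuration spaces}

Let $G$ be a simple algebraic group of adjoint type with Lie algebra $\g$. We fix $N\ge5$ and flag varieties $X_i=G/P_i$, $i=1,\ldots,N$, such that
\begin{equation}\label{Demazure-eq}
H^0(X_i,T_{X_i})=\g.
\end{equation}
By \cite{Demazure}, this holds for every proper parabolic subgroup, with the exception of the projective space in type $C$, the spinor variety in type $B$
and the quadric in type $G_2$. The variety $X_i$ is called {\it cominuscule} if the nilradical of the Lie algebra of $P_i$ is abelian. We set
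$$Y=X_1\times\ldots\times X_N, \qquad I=\{i \ |\ X_i \text{ is not cominuscule}\}.$$

\begin{definition}
A {\it configuration space} is a variety $M$ which is the base of a principal $G$-bundle $q:U\to M$, where $U\subset Y$ is a $G$-invariant open subset
whose complement has codimension at least $4$.
\end{definition}

The standard quotients of geometric invariant theory \cite{MFK} provide examples.

\begin{lemma}\label{GIT-lem}
(i) Let $G=\PGL_r$ and $X_i=\PP^{r-1}$, where $\gcd(N,r)=1$ and $N\ge r+6$. Then the GIT quotient of $Y$ with respect to $\om_Y^{-1}$
is a configuration space. It is a smooth projective Fano variety.

\noindent
(ii) For every $G$ there is $N_0$ such that for $N\ge N_0$ and any $X_1,\ldots,X_N$, the quotient of the set of
$\om_Y^{-1}$-stable points with trivial stabilizer is a configuration space.
\end{lemma}

\begin{proof}
By Luna's slice theorem, the quotient map is a principal bundle on the set of stable points with trivial stabilizer.

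\noindent
(i) A collection of lines in $\CC^r$ fails to be stable if and only if a subspace of some dimension $0<j<r$ contains $m\ge Nj/r$ of them.
Since $\gcd(N,r)=1$, this inequality is strict, so every semistable point is stable. The corresponding locus has codimension at least
$$(m-j)(r-j)>\frac{j(r-j)(N-r)}{r}\ge \frac{6(r-1)}{r}\ge3.$$
The matrices preserving $N$ given lines form an algebra, so all stabilizers are connected. Hence those of stable points are trivial.
Finally, $q^*\om_M^{-1}\simeq\om_Y^{-1}|_U$, so $\om_M^{-1}$ is the GIT polarization.

\noindent
(ii) If $(u_1,\ldots,u_N)\in Y$ is not stable, then the Hilbert--Mumford weights satisfy $\sum_i\mu(u_i,\lambda)\le0$ for a nontrivial
one-parameter subgroup $\lambda$. Choose a maximal torus and a Borel subgroup $B$ for which $\lambda$ is dominant.
Each $\mu(u_i,\cdot)$ is linear on the dominant cone and depends only on the $B$-orbit of $u_i$, so we can assume that $\lambda$ is a fundamental coweight.
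Then $\mu(u_i,\lambda)\ge1$ if $u_i$ is in the open $B$-orbit, and $\mu(u_i,\lambda)\ge -K$ in general, where $K>0$ depends only on $G$.
Hence at least $N/(K+1)$ of the $u_i$ lie outside the open $B$-orbits. Thus the non-stable locus has codimension at least $N/(K+1)-\dim G/B$.

An element $g\ne1$ acts nontrivially on every $X_i$, so its fixed locus in $Y$ has codimension at least $N$.
Hence the locus of points with nontrivial stabilizer has codimension at least $N-\dim G$.
\end{proof}

From now on $M$ denotes a configuration space.

\subsection{Bivector fields}

Fix a basis $(e_\alpha)$ of $\g$, orthonormal for the Killing form. The structure constants $f_{\alpha\beta\gamma}$ are then totally antisymmetric.
We denote by $e^i_\alpha$ the vector field on $Y$ given by the action of $e_\alpha$ on the $i$th factor, with the sign that makes this a homomorphism of Lie algebras,
and we set $e^\Delta_\alpha=\sum_i e^i_\alpha$.
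A $G$-invariant polyvector field on $Y$ projects to a polyvector field on $M$, and this projection preserves Schouten brackets.

\begin{lemma}\label{descent-lem}
(i) Every bivector field on $M$ is the projection of a $G$-invariant bivector field on $Y$.

\noindent
(ii) Let $p=2$ or $3$. A $G$-invariant $p$-vector field on $Y$ projects to zero if and only if it has the form
$\sum_\alpha e^\Delta_\alpha\we\psi(e_\alpha)$ for a $G$-equivariant linear map $\psi:\g\to H^0(Y,\bw^{p-1}T_Y)$.
\end{lemma}

\begin{proof}
By Bott's theorem \cite{Bott} and the K\"unneth formula, $\OO_Y$ and $T_Y$ have no higher cohomology. Since $Y\setminus U$ has codimension at least $4$,
restriction to $U$ does not change the cohomology of a vector bundle in degrees $\le2$. Therefore
\begin{equation}\label{vanishing-eq}
H^1(U,\OO)=H^2(U,\OO)=H^1(U,T_U)=0,
\end{equation}
and $H^0(U,\bw^pT_U)=H^0(Y,\bw^pT_Y)$.

Let $K_p$ be the kernel of $\bw^pT_U\to q^*\bw^pT_M$. The exact sequence $0\to\g\ot\OO\to T_U\to q^*T_M\to0$ gives the Koszul resolutions
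$$0\to S^2\g\ot\OO\to\g\ot T_U\to K_2\to0,$$
$$0\to S^3\g\ot\OO\to S^2\g\ot T_U\to\g\ot\bw^2T_U\to K_3\to0.$$
By \eqref{vanishing-eq}, we have $H^1(U,K_2)=0$, and the maps $\g\ot H^0(U,\bw^{p-1}T_U)\to H^0(U,K_p)$ are surjective for $p=2,3$.
Both assertions follow by taking $G$-invariants, which is an exact functor.
\end{proof}

For a skew-symmetric $N\times N$ matrix $a=(a_{ij})$ we set
$$\Omega_{ij}=\sum_\alpha e^i_\alpha\we e^j_\alpha,\qquad \Pi_a=\sum_{i<j}a_{ij}\Omega_{ij},\qquad c_{ijk}=a_{ij}+a_{jk}+a_{ki}.$$
Let $Z_N$ denote the vector space of the alternating arrays $c=(c_{ijk})$ obtained in this way. We have $c=0$ if and only if $a_{ij}=v_i-v_j$ for some $v\in\CC^N$.
In particular, $\dim Z_N=\binom{N-1}{2}$.

\begin{prop}\label{bivector-prop}
The projection of $\Pi_a$ to $M$ depends only on $c$, and this gives an isomorphism $Z_N\simeq H^0(M,\bw^2T_M)$.
\end{prop}

\begin{proof}
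For $p>0$ there are no nonzero $G$-invariant $p$-vector fields on $X_i$, since a maximal torus of $P_i$ has no zero weight on the $p$th exterior power
of the tangent space at the base point. Hence, by \eqref{Demazure-eq} and the K\"unneth formula, the fields $\Omega_{ij}$ with $i<j$ form a basis of $H^0(Y,\bw^2T_Y)^G$.
Every equivariant map $\g\to H^0(Y,T_Y)$ has the form $e_\alpha\mapsto\sum_jv_je^j_\alpha$. So by Lemma \ref{descent-lem}(ii), $\Pi_a$ projects to zero
exactly when $c=0$. Surjectivity is Lemma \ref{descent-lem}(i).
\end{proof}

\subsection{The Jacobi identity}

Let $W_N$ be the space of arrays $b=(b_{ij})_{i\ne j}$ with $b_{ij}=b_{ji}$. Define the affine scheme $\UU_N\subset Z_N\times W_N$ by the equations
\begin{equation}\label{FS-eq}
c_{ijk}^2=b_{ij}+b_{jk}+b_{ki}\qquad (i,j,k \text{ distinct}).
\end{equation}
Let $\UU_N^I\subset\UU_N$ be the closed subscheme given by the additional equations
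\begin{equation}\label{I-eq}
b_{ij}=b_{ik}\qquad (i\in I,\ j\neq i,\ k\ne i).
\end{equation}

\begin{lemma}\label{embedding-lem}
The projection $\UU_N\to Z_N$ is a closed embedding. For $N=5$ it is an isomorphism, so $\UU_5\simeq\Aff^6$.
\end{lemma}

\begin{proof}
Set $s_{ijk}=b_{ij}+b_{jk}+b_{ki}$. Then $s_{ijk}+s_{ijl}-s_{ikl}-s_{jkl}=2(b_{ij}-b_{kl})$. If $s=0$, then $b$ takes equal values on disjoint pairs.
Since $N\ge5$, it follows that $b$ is constant, and hence zero. Thus the linear map $b\mapsto s$ is injective. For $N=5$ its source and target
both have dimension $10$.
\end{proof}

\begin{prop}\label{Jacobi-prop}
The isomorphism of Proposition \ref{bivector-prop} identifies the scheme $\Pois(M)$ with $\UU_N^I$.
\end{prop}

\begin{proof}
{\bf Step 1.} For any indices $i,j,k$, not necessarily distinct, consider the invariant trivector field
$$\Phi_{ijk}=\sum_{\alpha,\beta,\gamma}f_{\alpha\beta\gamma}\,e^i_\alpha\we e^j_\beta\we e^k_\gamma.$$
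It is symmetric in $i,j,k$, and $\sum_k\Phi_{ijk}$ projects to zero on $M$.
Since vector fields on different factors commute, we have
$$[\Pi_a,\Pi_a]=\sum_{i,j,k}a_{ij}a_{ik}\sum_{\alpha,\beta}[e^i_\alpha,e^i_\beta]\we e^j_\alpha\we e^k_\beta=\sum_{i,j,k}a_{ij}a_{ik}\Phi_{ijk},$$
where the sums are over all ordered triples. Symmetrizing the coefficients gives
$$[\Pi_a,\Pi_a]=-\frac16\sum_{i,j,k}\big(c_{ijk}^2-a_{ij}^2-a_{jk}^2-a_{ki}^2\big)\Phi_{ijk}.$$
The contributions of $a_{ij}^2$, $a_{jk}^2$ and $a_{ki}^2$ project to zero, and $c_{ijk}=0$ if two indices coincide.
Hence $[\Pi_a,\Pi_a]$ has the same projection as $-\sum_{i<j<k}c_{ijk}^2\Phi_{ijk}$.

It remains to prove the following linear statement: the field
$$\Theta=\sum_{i<j<k}s_{ijk}\Phi_{ijk}$$
projects to zero if and only if $s_{ijk}=b_{ij}+b_{jk}+b_{ki}$ for some $b\in W_N$ satisfying \eqref{I-eq}.

\medskip

\noindent
{\bf Step 2.} Consider the equivariant map
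$$\phi_i:\g\to H^0(X_i,\bw^2T_{X_i}),\qquad \phi_i(e_\gamma)=\sum_{\alpha,\beta}f_{\alpha\beta\gamma}\,e^i_\alpha\we e^i_\beta.$$
The Killing form identifies the cotangent space at the base point of $X_i$ with the nilradical $\mathfrak n_i$. The value of $\phi_i(e)$
on $\xi,\xi'\in\mathfrak n_i$ is $2(e,[\xi,\xi'])$. Therefore $\phi_i\ne0$ if and only if $i\in I$.

\medskip

\noindent
{\bf Step 3.} By the K\"unneth formula, an equivariant map $\psi:\g\to H^0(Y,\bw^2T_Y)$ consists of equivariant maps $\psi_i:\g\to H^0(X_i,\bw^2T_{X_i})$
and of invariant tensors $\psi_{ij}\in\g^{\ot3}$ for $i<j$. Since $\g$ is simple, $\Hom_G(\bw^2\g,\g)$ is spanned by the Lie bracket.
So the antisymmetrization of an invariant tensor in any two of its indices is a multiple of $f$. It follows that
$$\psi_{ij}=b_{ij}f+\sigma_{ij},$$
where $b_{ij}\in\CC$ and $\sigma_{ij}$ is totally symmetric. Put $b_{ji}=b_{ij}$. The trivector field
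$\sum_\alpha e^\Delta_\alpha\we\psi(e_\alpha)$ has the following K\"unneth components.
\begin{itemize}
\item In $H^0(T_{X_i})\ot H^0(T_{X_j})\ot H^0(T_{X_k})=\g^{\ot 3}$, for $i<j<k$, the component is the sum of $(b_{ij}+b_{jk}+b_{ki})f$ and a totally symmetric tensor.
\item In $H^0(\bw^2T_{X_i})\ot H^0(T_{X_j})=\Hom(\g,H^0(\bw^2T_{X_i}))$, for $i\ne j$, the component is $b_{ij}\phi_i+\psi_i$.
The symmetric tensors do not contribute here.
\item In $H^0(\bw^3T_{X_i})$ the component is $G$-invariant, and hence zero.
\end{itemize}

Suppose $\Theta$ projects to zero. By Lemma \ref{descent-lem}(ii), it arises from some $\psi$. The components of the first kind give
$s_{ijk}=b_{ij}+b_{jk}+b_{ki}$. Those of the second kind give $b_{ij}\phi_i=-\psi_i$ for all $j\ne i$, which implies \eqref{I-eq} by Step 2.

Conversely, suppose we are given $b$ as in Step 1. Then $b_{ij}\phi_i$ does not depend on $j$. So we can take $\psi_{ij}=b_{ij}f$ and $\psi_i=-b_{ij}\phi_i$,
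and this $\psi$ gives $\Theta$.
\end{proof}

\section{Curves of genus one and the Frobenius--Stickelberger equations}\label{curves-sec}

\subsection{Invariants of a pointed curve}

\begin{definition}
An {\it $N$-pointed CY-curve} over a Noetherian $\CC$-scheme is a collection $(C,p_1,\ldots,p_N,\eta)$, where
\begin{itemize}
\item $C$ is a flat projective family whose geometric fibers are reduced connected Gorenstein curves;
\item the $p_i$ are disjoint sections through the smooth locus, such that $D=p_1+\ldots+p_N$ is relatively ample;
\item $\eta$ is a trivialization of the relative dualizing sheaf.
\end{itemize}
\end{definition}

\begin{theorem}\label{moduli-thm}
For $N\ge5$, the scheme $\UU_N$ is the fine moduli space of $N$-pointed CY-curves.
\end{theorem}

The proof takes up the rest of this section. All our constructions are canonical and commute with base change, so we can work over a Noetherian $\CC$-algebra $R$.

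Let $(C,p_\bullet,\eta)$ be an $N$-pointed CY-curve over $R$, and let $t_i$ be the formal parameter at $p_i$ with $dt_i=\eta$.
If $E$ is a nonzero effective combination of the $p_i$, then $H^1(\OO(E))$ vanishes on every fiber, being dual to $H^0(\OO(-E))$. Hence there is an exact sequence
\begin{equation}\label{residue-seq}
0\to R\to H^0(C,\OO(E))\to H^0(C,\OO(E)|_E)\to R\to0,
\end{equation}
in which the last map sends a polar part $\varphi$ to the sum of the residues of $\varphi\eta$.
In particular, there are unique functions $h_{ij}\in H^0(\OO(p_i+p_j))$, for $i\ne j$, and $x_i\in H^0(\OO(2p_i))$ with the expansions
$$h_{ij}=t_i^{-1}+O(t_i),\qquad x_i=t_i^{-2}+O(t_i)$$
at $p_i$. We define the {\it invariants} of the curve by
$$c_{ijk}=h_{ij}(p_k),\qquad b_{ij}=x_i(p_j).$$
Replacing $\eta$ by $\lambda^{-1}\eta$ multiplies $c$ by $\lambda$ and $b$ by $\lambda^2$.

\begin{lemma}\label{invariants-lem}
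The pair $(c,b)$ is an $R$-point of $\UU_N$, and for distinct $i,j,k$ one has
\begin{equation}\label{relations-eq}
h_{ji}=-h_{ij},\qquad h_{ij}+h_{jk}+h_{ki}=c_{ijk},\qquad h_{ij}^2=x_i+x_j+b_{ij}.
\end{equation}
\end{lemma}

\begin{proof}
The residue theorem for $h_{ij}\eta$ and for $h_{ij}^2\eta$ shows that $h_{ij}=-t_j^{-1}+O(t_j)$ at $p_j$. This is the first relation.
The function $h_{ij}+h_{jk}+h_{ki}$ has no poles and its value at $p_k$ is $h_{ij}(p_k)$, which gives the second. It follows that $c$ is alternating and
$$c_{jkl}=c_{1jk}+c_{1kl}+c_{1lj}.$$
So $c$ lies in $Z_N\ot R$: we can take $a_{jk}=c_{1jk}$ and $a_{1j}=0$.

The residue theorem for $x_ih_{ij}\eta$ gives $h_{ij}=t_i^{-1}+b_{ij}t_i+\ldots$. Therefore the function $h_{ij}^2-x_i-x_j$, which has no poles, takes the value
$2b_{ij}-b_{ji}$ at $p_i$ and the value $2b_{ji}-b_{ij}$ at $p_j$. Hence $b_{ij}=b_{ji}$ and the third relation holds. Evaluating it at $p_k$ we get \eqref{FS-eq}.
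\end{proof}

\subsection{Recovering the curve from its invariants}

For any $(c,b)\in\UU_N(R)$, let $A(c,b)$ be the commutative $R$-algebra with generators $h_{ij}$, $x_i$ and relations \eqref{relations-eq}.
We filter it by giving $h_{ij}$ degree $1$ and $x_i$ degree $2$. Set $x=x_1$ and $y_j=h_{1j}$ for $j\ge2$. Then
$$h_{jk}=y_k-y_j+c_{1jk},\qquad x_j=y_j^2-x-b_{1j}.$$
Substituting these expressions into \eqref{relations-eq} and using \eqref{FS-eq}, we see that $A(c,b)$ is generated by $x,y_2,\ldots,y_N$ with the defining relations
\begin{equation}\label{quadrics-eq}
y_jy_k-c_{1jk}(y_k-y_j)-b_{1j}-b_{1k}=x\qquad(2\le j<k\le N).
\end{equation}

Let $\epsilon_1,\ldots,\epsilon_N$ be the primitive idempotents of $\CC^N$. Consider the graded subalgebra $S\subset\CC^N[s]$ given by
$$S_0=\CC\cdot1,\qquad S_1=\Big\{\sum v_i\epsilon_is\ \Big|\ \sum v_i=0\Big\},\qquad S_m=\CC^Ns^m\ \text{ for } m\ge2.$$

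\begin{lemma}\label{graded-lem}
The assignment $x\mapsto\epsilon_1s^2$, $y_j\mapsto(\epsilon_1-\epsilon_j)s$ defines an isomorphism
$$\CC[x,y_2,\ldots,y_N]/(y_jy_k-x)_{j<k}\simeq S.$$
The algebra $S$ is generated in degree $1$ and is Gorenstein, with the Hilbert series $(1+(N-2)s+s^2)/(1-s)$.
\end{lemma}

\begin{proof}
In the quotient algebra we have $xy_j=y_jy_ky_l=xy_k$ for distinct $j,k,l$. So its component of degree $m\ge2$ is spanned by
$y_2^m,\ldots,y_N^m$ and $xy_2^{m-2}$. The images of these elements form a basis of $S_m$. The components of degree $0$ and $1$ are clear.
The normalization of $S$ is $\CC^N[s]$, and the conductor is $\mathfrak c=s^2\CC^N[s]$. Since $\dim\CC^N[s]/S=N=\dim S/\mathfrak c$, the algebra $S$ is Gorenstein.
\end{proof}

Comparing this presentation with \eqref{quadrics-eq}, we get a surjection
\begin{equation}\label{surjection-eq}
S\ot R\to\gr A(c,b).
\end{equation}

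\begin{lemma}\label{recover-lem}
Let $(c,b)$ be the invariants of an $N$-pointed CY-curve. Then the natural map $A(c,b)\to H^0(C\setminus D,\OO)$ is an isomorphism of filtered algebras,
where the target is filtered by the order of the pole along $D$. In particular, $(C,p_\bullet,\eta)$ is determined by $(c,b)$ up to a unique isomorphism.
\end{lemma}

\begin{proof}
By \eqref{residue-seq}, taking the leading coefficients at the points $p_i$ identifies $\gr H^0(C\setminus D,\OO)$ with $S\ot R$.
The composition of \eqref{surjection-eq} with the map to this algebra is the identity, which proves the first assertion.
Since $D$ is ample, $C$ is the $\Proj$ of the Rees algebra of $A(c,b)$. The points $p_i$ are recovered from the poles of the $h_{ij}$,
and $\eta$ from the condition $\Res_{p_1}h_{12}\eta=1$.
\end{proof}

For an arbitrary solution of \eqref{FS-eq} the system \eqref{quadrics-eq} is overdetermined, and we have to check that it still defines a curve.

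\begin{lemma}\label{flat-lem}
The map \eqref{surjection-eq} is an isomorphism for every $(c,b)\in\UU_N(R)$.
\end{lemma}

\begin{proof}
Let us look for a solution of \eqref{quadrics-eq} of the form $x=t^{-2}$, $y_j=t^{-1}w_j$, with $w_j\in1+tR[\![t]\!]$. The equations become
\begin{equation}\label{Hensel-eq}
w_jw_k-tc_{1jk}(w_k-w_j)-t^2(b_{1j}+b_{1k})=1.
\end{equation}
Fix distinct $j,k,l\ge2$ and consider only the three equations involving $w_j,w_k,w_l$. Their Jacobian determinant at $t=0$ is $\pm2$.
So they have a unique solution, and its coefficients are universal polynomials in the entries of $c$ and $b$ with indices in $\{1,j,k,l\}$.
Denote the $j$th component of this solution by $w_j^{kl}=w_j^{lk}$.

We claim that $w_j^{kl}=w_j^{km}$ for distinct $j,k,l,m\ge 2$. This assertion involves only five indices,
so it says that certain regular functions on $\UU_5\simeq\Aff^6$ vanish. They vanish at the invariants of any $5$-pointed CY-curve over $\CC$. Indeed,
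there is a formal parameter $t=t_1+\ldots$ at $p_1$ with $x_1=t^{-2}$, and the expansions of the $h_{1j}$ in $t$ solve all the equations \eqref{quadrics-eq}.
Now the smooth $5$-pointed CY-curves are parametrized, without repetitions, by a $6$-dimensional variety: one chooses a smooth Weierstrass cubic with
its standard differential, takes $p_1$ at infinity and picks four more points. By Lemma \ref{recover-lem}, this variety maps injectively to $\Aff^6$.
So its image is dense, and the claim follows.

Thus $w_j=w_j^{kl}$ does not depend on $k$ and $l$, and these series satisfy all the equations \eqref{Hensel-eq}. We obtain a homomorphism
$\beta_1:A(c,b)\to R(\!(t)\!)$, under which $h_{1j}$ has polar part $t^{-1}$, while $h_{jk}$ is regular for $j,k\ne1$.
The relations \eqref{relations-eq} are symmetric in the indices, so there is a similar homomorphism $\beta_i$ for each $i$.
These homomorphisms are compatible with the filtration by the order of the pole, so they induce a map $\gr A(c,b)\to R^N[s]$, where $s=t^{-1}$.
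It sends $h_{ij}$ to $(\epsilon_i-\epsilon_j)s$. Since $S$ is generated in degree $1$, its composition with \eqref{surjection-eq} is the inclusion of $S\ot R$.
Hence \eqref{surjection-eq} is injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{moduli-thm}]
In view of Lemmas \ref{invariants-lem} and \ref{recover-lem}, it suffices to construct a curve with given invariants $(c,b)\in\UU_N(R)$.
Let $\mathcal R$ be the Rees algebra of $A(c,b)$, let $z\in\mathcal R_1$ be the element corresponding to $1$, and set $C=\Proj\mathcal R$.
By Lemma \ref{flat-lem}, $\mathcal R$ is free over $R$ and $\mathcal R/(z)=S\ot R$. So $C$ is flat and projective, and $D=\{z=0\}$ is a relatively ample
Cartier divisor consisting of $N$ disjoint sections $p_i$, one for each $\epsilon_i$. In particular, $C$ is smooth over $R$ along $D$.

By Lemma \ref{graded-lem}, the geometric fibers of $\mathcal R$ are Gorenstein of dimension $2$, with the Hilbert series $(1+(N-2)s+s^2)/(1-s)^2$, which has degree $0$.
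Hence the fibers of $C$ are connected Gorenstein curves with trivial dualizing sheaf. They are reduced, since they are Cohen--Macaulay and each of their
components meets $D$. The relative dualizing sheaf is therefore pulled back from the base, and it has a unique trivialization $\eta$ with $\Res_{p_1}h_{12}\eta=1$.

It remains to compute the invariants. The leading term of $h_{ij}$ is $(\epsilon_i-\epsilon_j)s$, so its only poles are simple ones at $p_i$ and $p_j$.
By \eqref{relations-eq}, the residue of $h_{ij}\eta$ at $p_i$ does not depend on $j$, and by the residue theorem it does not depend on $i$. Thus it is equal to $1$.
Next, $2x_i$ differs by a constant from $h_{ij}^2+h_{ik}^2-h_{jk}^2$ for every choice of $j$ and $k$, so $x_i$ is regular away from $p_i$. Hence
$$\Res_{p_i}h_{ij}^2\eta=\Res_{p_i}x_i\eta=0,$$
which means that $h_{ij}=t_i^{-1}+O(t_i)$. So the generators $h_{ij}$ are the functions attached to $(C,p_\bullet,\eta)$ before Lemma \ref{invariants-lem}.
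By \eqref{relations-eq}, this curve has the prescribed invariant $c$, and $b$ is determined by $c$ (see Lemma \ref{embedding-lem}).
\end{proof}

\section{Classification of Poisson structures}\label{classification-sec}

\subsection{The list of brackets}

Consider the following skew-symmetric matrices $a$. In the last two cases we fix a surjection $\nu:\{1,\ldots,N\}\to\{1,\ldots,m\}$, whose fibers we call {\it blocks}.
\begin{itemize}
\item[(E)] For a lattice $\Lambda\subset\CC$ with the Weierstrass zeta function $\zeta$, and $z_i\in\CC$ distinct modulo $\Lambda$,
$$a_{ij}=\zeta(z_i-z_j).$$
\item[(T)] For $\kappa\in\CC^*$, and $w_i\in\CC^*$ distinct within each block,
$$a_{ij}=\kappa\,\frac{w_i+w_j}{w_i-w_j}\ \text{ if }\nu(i)=\nu(j),\qquad a_{ij}=\kappa\sgn(\nu(i)-\nu(j))\ \text{ otherwise}.$$
\item[(R)] For $z_i\in\CC$ distinct within each block,
$$a_{ij}=\frac1{z_i-z_j}\ \text{ if }\nu(i)=\nu(j),\qquad a_{ij}=0\ \text{ otherwise}.$$
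\end{itemize}

\begin{theorem}\label{main-thm}
Let $M$ be a configuration space.

\noindent
(i) If all the $X_i$ are cominuscule, then the scheme $\Pois(M)$ is the fine moduli space of $N$-pointed CY-curves.

\noindent
(ii) In general, Poisson structures on $M$ are in bijection with the isomorphism classes of $N$-pointed CY-curves over $\CC$ such that,
for every $i\in I$, the point $p_i$ is the only marked point on its irreducible component.

\noindent
(iii) The Poisson structures on $M$ are exactly the projections of $\sum_{i<j}a_{ij}\Omega_{ij}$, where either $a$ is of type (E) and $I=\emptyset$,
or $a$ is of type (T) or (R) and $\{i\}$ is a block for every $i\in I$.
\end{theorem}

\begin{proof}
Part (i) follows from Proposition \ref{Jacobi-prop} and Theorem \ref{moduli-thm}. For (ii) and (iii) we have to compute the invariants of all CY-curves over $\CC$
and to interpret \eqref{I-eq}.

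A CY-curve has arithmetic genus one. It has no rational tails, since $\om_C$ has negative degree on such a tail.
By \cite[Sec.\ 3.1]{Smyth}, a reduced connected Gorenstein curve of genus one without rational tails is one of the following:
a smooth elliptic curve; a cycle of $m\ge1$ projective lines; a union of $m\ge1$ projective lines glued at an elliptic $m$-fold point.
In each case we give expressions $\zeta_i$ such that $\zeta_i=t_i^{-1}+O(t_i)$ at $p_i$, the differences $\zeta_i-\zeta_j$ are sections of $\OO_C(p_i+p_j)$,
and $\zeta_j(p_i)=a_{ij}$ for a matrix $a$ from our list. It then follows that $h_{ij}=\zeta_i-\zeta_j+a_{ij}$, so that $c_{ijk}=a_{ij}+a_{jk}+a_{ki}$.

\smallskip

\noindent
(E) Here $C=\CC/\Lambda$ and $\eta=dz$. We take $\zeta_i=\zeta(z-z_i)$, and we have $x_i=\wp(z-z_i)$.

\smallskip

\noindent
(T) Each line has a coordinate $w$, and its point $w=\infty$ is glued to the point $w=0$ of the next line, cyclically.
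On every line $\eta=dw/(2\kappa w)$, and $p_i$ is the point $w_i$ of the line $\nu(i)$. We take $\zeta_i=\kappa(w+w_i)/(w-w_i)=\kappa\coth(\kappa t_i)$ on this line,
$\zeta_i=-\kappa$ on the lines with smaller numbers, and $\zeta_i=\kappa$ on those with larger numbers. All the $\zeta_i$ have the same jump at the last node,
so their differences are functions on $C$. We have
$$x_i=\frac{\kappa^2}{3}+\frac{4\kappa^2ww_i}{(w-w_i)^2}$$
on the line $\nu(i)$, and $x_i=\kappa^2/3$ on the others.

\smallskip

\noindent
(R) Each line has a coordinate $z$ with $\eta=dz$, and $p_i$ is the point $z_i$ of the line $\nu(i)$. The singular point is $z=\infty$.
Its local ring consists of the collections of germs that have the same value on all lines and whose coefficients of $1/z$ add up to zero.
We take $\zeta_i=1/(z-z_i)$ on the line $\nu(i)$, and $\zeta_i=0$ on the others. We have $x_i=\zeta_i^2$.

\smallskip

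Finally, \eqref{I-eq} says that for $i\in I$ the function $x_i$ takes the same value at all the points $p_j$ with $j\ne i$. If $C$ is irreducible, this is impossible,
because $x_i$ has degree $2$ and $N\ge5$. If $C$ is reducible, the above formulas show that $x_i$ has one and the same value on all the components not containing $p_i$,
and that it does not take this value at any smooth point of $C$ on the component of $p_i$. Since every component contains a marked point,
the condition holds exactly when $p_i$ is the only marked point on its component.
\end{proof}

\begin{corollary}\label{components-cor}
(i) If all the $X_i$ are cominuscule, then $\Pois(M)$ is irreducible of dimension $N+1$, and the brackets of type (E) are dense in it.

\noindent
(ii) If no $X_i$ is cominuscule, then the Poisson structures on $M$ form $(N-1)!/2$ lines through the origin. These lines are spanned by the projections of
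$\sum_{i<j}\Omega_{\tau(i)\tau(j)}$, where $\tau$ is a permutation.
\end{corollary}

\begin{proof}
(i) The smooth $N$-pointed CY-curves form an irreducible family of dimension $N+1$, so it is enough to prove the density.
As the lattice degenerates, $\zeta(z)$ tends to $\kappa\coth(\kappa z)-\kappa^2z/3$ or to $1/z$, and the linear term does not affect $c$.
This gives the types (T) and (R) with one block. To get arbitrary blocks, replace $w_i$ by $T^{\nu(i)}w_i$ (respectively, $z_i$ by $z_i+\nu(i)T$) and let $T\to\infty$.

\noindent
(ii) All blocks have one element. Type (R) then gives zero. In type (T) we have $c_{ijk}=\pm\kappa$, where the sign records the cyclic order of
$\nu(i),\nu(j),\nu(k)$. So the lines correspond to cyclic orders up to reversal.
\end{proof}

\begin{example}
Let $M=(\PP^1)^N/\!/\PGL_2$, with $N\ge9$ odd. By Lemma \ref{GIT-lem}(i), this is a smooth Fano variety of dimension $N-3$.
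In terms of affine coordinates $u_i$ on the factors, $\Omega_{ij}$ is a constant multiple of $(u_i-u_j)^2\partial_{u_i}\we\partial_{u_j}$.
Thus every Poisson bracket on $M$ is obtained by restricting to functions of cross-ratios the bracket
$$\{u_i,u_j\}=a_{ij}(u_i-u_j)^2,$$
where $a$ is of type (E), (T) or (R).
\end{example}

\subsection{Pencils of Poisson structures}

Two Poisson structures are {\it compatible} if all their linear combinations are Poisson. In the existence part of the next result we use an argument of
Hua--Polishchuk \cite{HP2}: a bracket that depends regularly and homogeneously with degree one on a nonzero anticanonical section depends on it linearly.

\begin{theorem}\label{pencil-thm}
Assume that all the $X_i$ are cominuscule, and let $\Pi$ be a Poisson structure of type (E) on $M$. Then $\Pi$ is compatible with a Poisson structure
not proportional to it if and only if $N\le9$.
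\end{theorem}

\begin{proof}
Let $(E,p_\bullet,\eta)$ be the smooth curve corresponding to $\Pi$. We view $\UU_N$ as a cone in $Z_N$.

Assume that $N\le9$. Complete the $p_i$ to nine distinct points, and embed $E$ in $\PP^2$ using a cube root of $\OO_E(p_1+\ldots+p_9)$.
Then the nine points form the base scheme of a pencil of cubics containing $E$. Let $V$ be the $2$-dimensional space of their equations.
Every member of the pencil is smooth at the base points, and each of its components contains one of them, so it is reduced.
We trivialize the dualizing sheaf of the cubic $F=0$ by the Poincar\'e residue of $\theta/F$, where $\theta$ is a fixed generator of $H^0(\PP^2,\om_{\PP^2}(3))$.
This gives a $9$-pointed CY-curve over $V\setminus\{0\}$. Its invariant $c$ is regular and homogeneous of degree $1$, hence linear.
Keeping only the indices $\le N$, we obtain a linear map $V\to Z_N$ whose image lies in $\UU_N$ and contains $\Pi$.
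Suppose this map has rank one. Then it is constant on an affine line in $V$ not passing through $0$. By Theorem \ref{moduli-thm}, the smooth members
of the pencil form a trivial family over an open subset of this line. So $\PP^2$ is birational to $E\times\Aff^1$, which is absurd.
Hence the image is $2$-dimensional.

Conversely, let $V\subset\UU_N$ be a $2$-dimensional linear subspace containing $\Pi$, and consider the universal curve over $V$.
By \eqref{residue-seq}, there is a unique $y\in H^0(\OO(3p_1))$ with $y=-2t_1^{-3}+O(t_1)$. The residue theorem for $x_1^2\eta$ shows that $x_1=t_1^{-2}+O(t_1^2)$.
So $y^2-4x_1^3$ has a pole of order at most $2$, and we get a relation
\begin{equation}\label{Weierstrass-eq}
y^2=4x_1^3-g_2x_1-g_3.
\end{equation}
Here $g_2$, $g_3$, $x_1(p_j)$ and $y(p_j)$ are homogeneous polynomials on $V$ of degrees $4$, $6$, $2$ and $3$.
Thus \eqref{Weierstrass-eq} is a Weierstrass model over $\PP V\simeq\PP^1$ with smooth generic fiber, in which the sections $p_j$, $j\ge2$,
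are disjoint from the zero section $p_1$.

If this model is not minimal, then $g_2$ and $g_3$ are constant multiples of $\ell^4$ and $\ell^6$ for a linear form $\ell$. Over the affine line $\ell=1$ the
Weierstrass curve is then a constant elliptic curve, so the sections $p_j$ are constant as well. Hence the invariant $c$ is constant on this line.
This is impossible, since $c$ is the inclusion $V\subset Z_N$.

So the model is minimal. Its minimal resolution $\Sigma$ is then a relatively minimal rational elliptic surface: it has Picard number $10$,
and all its sections are $(-1)$-curves (see \cite{Miranda}). The surface $\Sigma$ depends only on the generic fiber. Applying the same argument with each
$p_i$ in place of $p_1$, we see that $p_1,\ldots,p_N$ give pairwise disjoint $(-1)$-curves on $\Sigma$. Therefore $N\le9$.
\end{proof}

\end{document}
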